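\documentclass{amsart}

\usepackage{amsmath, amssymb}
\usepackage[linktocpage=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Order}{\mathcal{O}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Gm}{\mathbf{G}_{m}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\kbar}{\overline{k}}
\newcommand{\red}{\mathrm{red}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\Art}{\mathrm{Art}}
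\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\length}{length}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\MW}{MW}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Image}{Im}

\DeclareFontFamily{U}{wncy}{}
\DeclareFontShape{U}{wncy}{m}{n}{<->wncyr10}{}
\DeclareSymbolFont{mcy}{U}{wncy}{m}{n}
\DeclareMathSymbol{\Sha}{\mathord}{mcy}{"58}

\title[The $\mu$-invariant formula]
{The $\mu$-invariant formula and the main conjecture
for abelian varieties over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Iwasawa invariants; abelian varieties; function fields; Cartier modules}

\begin{document}

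\begin{abstract}
We prove the $\mu$-invariant formula of Ulmer and Lai--Longhi--Suzuki--Tan--Trihan
for every abelian variety over a function field in one variable
with perfect constant field of characteristic $p>0$.
Nothing is assumed about reduction or Tate--Shafarevich groups.
The isogeny formula of Ghosh--Ray--Suzuki is the difference of two instances of it.
For finite constant fields, we deduce the Iwasawa main conjecture
over the unramified $\Z_p$-extension without the semistability hypothesis.
The method also computes the Euler characteristic of a finite flat group scheme
on a projective scheme of any dimension.
\end{abstract}

\maketitle

\tableofcontents


\section{Introduction}

Ghosh--Ray--Suzuki \cite{GRS26}, in analogy with Schneider \cite{Sch87},
determine how the $\mu$-invariant of an abelian variety
over the unramified $\Z_p$-extension of a function field
varies in an isogeny class.
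For the invariant itself there is a conjectural formula,
which comes from the work of Ulmer \cite{Ulm19}
and of Lai--Longhi--Suzuki--Tan--Trihan \cite{LLSTT21}.
In this paper, we will prove that formula in general.

Let $X$ be a geometrically connected, proper, smooth curve of genus $g$
over a finite field $k$ of characteristic $p$ with $q$ elements,
and let $K=k(X)$.
Let $A/K$ be an abelian variety and $\cA/X$ its N\'eron model.
Write $h(A)=-\deg\Lie\cA$ for its Faltings height
and $\tau(A)$ for the dimension of its $K/k$-trace.
Let $K_\infty/K$ be the constant $\Z_p$-extension,
$\gamma\in\Gal(K_\infty/K)$ the arithmetic Frobenius
and $\Lambda=\Z_p[[\Gal(K_\infty/K)]]$.
Ochiai--Trihan \cite[Theorem 1.7]{OT09} show that the Pontryagin dual
\[
  \mathfrak{X}_A=\Sel(A/K_\infty)[p^\infty]^\vee,
\]
which we give the contragredient action, is finitely generated and torsion over $\Lambda$.
We normalize its $\mu$-invariant $\mu_{A/K}$ so that
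$q^{\mu_{A/K}}$ is the exact power of $p$ dividing its characteristic ideal.

The Hasse--Weil $L$-function of $A$ has the form $P_1(t)/(P_0(t)P_2(t))$,
where $P_i(0)=1$ and the reciprocal roots of $P_i$ have weight $i+1$
(\cite[Section 2.2]{LLSTT21}).
Let $v_q$ be the $p$-adic valuation with $v_q(q)=1$.
Writing $P_1(t)=\prod_\alpha(1-\alpha t)$, put
\[
  \theta_A=\sum_{v_q(\alpha)<1}(1-v_q(\alpha)).
\]
Our first result is the following:

\begin{theorem}[Theorem \ref{t:general}, Proposition \ref{p:L}] \label{t:A}
For every abelian variety $A/K$,
\[
  \mu_{A/K}=h(A)+(g-1)\dim A+\tau(A)-\theta_A.
\]
\end{theorem}

This was known when the Tate--Shafarevich groups in the tower are finite,
when $A$ is a Jacobian, and when $A$ is everywhere semistable
(\cite[Corollaries 2.5.1, 3.4.1 and Theorem 4.1.1]{LLSTT21}).
The general case is stated as an expectation in \cite[Section 14]{GRS26}.
As $\tau(A)$ and $\theta_A$ are isogeny invariants,
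the theorem contains the isogeny formula \cite[Theorem 1.3]{GRS26};
see Corollary \ref{c:isogeny}.

In fact we determine the whole characteristic ideal.

\begin{theorem}[Theorem \ref{t:IMC}] \label{t:B}
For every abelian variety $A/K$,
the characteristic ideal of $\mathfrak{X}_A$ is generated by
\[
  q^{\,h(A)+(g-1)\dim A+\tau(A)}\,P_1(q^{-1}\gamma^{-1}).
\]
\end{theorem}

This is the Iwasawa main conjecture for $A$ over $K_\infty$.
Lai--Longhi--Tan--Trihan \cite{LLTT16} prove it for semistable $A$.
A version with no hypothesis on reduction had been announced by Trihan
(see the survey \cite{BBL10}),
but \cite{LLTT16} leaves that case open,
pointing to the difficulty of integral $p$-adic cohomology over wildly ramified extensions.
The later works \cite{TV17, TTT26} treat other towers, again under semistability.
We do not consider ramified towers here.

The formula makes sense over any perfect field $k$ of characteristic $p$.
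One defines $\mu_{A/K}$ as the dimension of Suzuki's Tate--Shafarevich scheme $\bH^1(X,\cA)$,
and $\theta_A$ by the slopes of the $p$-adic intersection cohomology $\cH(A)$
(Definition \ref{d:H}).
We work in this generality, which is proposed in the final remark of \cite{GRS26}.

\begin{theorem}[Theorem \ref{t:general}] \label{t:C}
The formula of Theorem \ref{t:A} holds over every perfect field $k$ of characteristic $p>0$.
\end{theorem}

The proof goes through the cohomology $M^1=H^1(X,\cM(\cA))$
of the sheaf of $p$-typical curves on $\cA$.
It has two steps.
The first is integral: we show that $\mu_{A/K}$ is the size of the $p$-power torsion of $M^1$
(Theorem \ref{t:torsion}).
For this we represent a Selmer group with level structure by a group scheme,
and compute its dimension once from its perfection and once from its formal completion.
This step does not see the reduction type.
The second step identifies $M^1[1/p]$ with the part of $\cH(A)$ of slopes $<1$
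(Theorem \ref{t:slopes}).
That is a statement up to isogeny,
so it can be cut out of the case of a Jacobian by an idempotent.

For Jacobians, $M^1$ is the second Witt vector cohomology of a surface,
and the first step has its model in the theory of the formal Brauer group
and in the work of Milne and Illusie--Raynaud \cite{AM77, Mil75, IR83}.
Passing to congruence subgroups of $\cA$ is a device used by Kato--Trihan \cite{KT03}.
The second step follows the idea of Kahn \cite{Kah14},
who attaches to $A$ a summand of the transcendental motive of a surface
and relates it to $P_1$ and to the Tate module of the geometric Tate--Shafarevich group.

The same comparison of dimensions extends \cite[Theorem 1.2]{GRS26},
for finite group schemes, from curves to all projective schemes.

\begin{theorem}[Theorem \ref{t:euler}] \label{t:D}
Let $\cN$ be a finite flat group scheme over a projective $\F_q$-scheme $Y$,
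with Lie complex $R\Lie\cN$. Then
\[
  \prod_i(\#H^i(Y,\cN))^{(-1)^i}=q^{\chi(Y,R\Lie\cN)}.
\]
\end{theorem}

This uses a representability theorem of Bragg--Olsson \cite{BO21},
which is not needed for the other results.
For smooth $Y$, the Dieudonn\'e modules of the formal groups involved
are studied in \cite{BO26}.


\section{Notation and conventions} \label{s:notation}

Group schemes are commutative, and their cohomology is fppf cohomology.
For complexes of smooth group schemes it can be computed on the small \'etale site
(\cite[Theorem 11.7]{Gro68}).
A complex written $[G\to G']$ lies in degrees $-1$ and $0$.
For an abelian group $B$, put $V_pB=\Hom(\Q_p/\Z_p,B)\otimes\Q$.

Throughout, $k$ is a perfect field of characteristic $p>0$, $W=W(k)$ and $W_\Q=W[1/p]$.
For an $F$-isocrystal $H$ over $k$, let $H^{<1}$ be its part of slopes $<1$, and put
\[
  \theta(H)=\sum_{\lambda<1}(1-\lambda),
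\]
where $\lambda$ runs through the slopes with multiplicity.

The symbols $X,K,g,A,\cA,h(A),\tau(A)$ have the same meaning over $k$ as in the introduction.
If $k$ is algebraically closed, the group $\MW(A)=A(K)/\Tr_{K/k}(A)(k)$
is finitely generated by the Lang--N\'eron theorem \cite{Con06}.

We need the following facts from \cite[Proposition 2.7.8, Theorem 3.4.1]{Suz20a}
and \cite[Proposition 2.3.4]{Suz20b};
they are reviewed in \cite[Sections 3 and 6]{GRS26}.
Perfections of smooth group schemes over $k$ embed fully faithfully
into sheaves on the pro-\'etale site of ind-rational $k$-algebras.
These algebras are perfect and include all perfect field extensions of $k$.
The sheaf $\bH^i(X,\cA)$ associated with $k'\mapsto H^i(X_{k'},\cA)$
is the perfection of a smooth group scheme,
and its value at an algebraically closed field $k'$ is $H^i(X_{k'},\cA)$.
It has dimension $\tau(A)$ for $i=0$,
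has unipotent identity component for $i=1$,
is \'etale for $i=2$, and vanishes for $i>2$.
We set
\[
  \mu_{A/K}=\dim\bH^1(X,\cA).
\]
For finite $k$, this is the $\mu$-invariant of the introduction
by \cite[Theorem 2.4.3]{LLSTT21}.


\section{Cartier modules of cohomology groups}

In this section $k$ is algebraically closed.

By a \emph{Cartier module} we mean a left module over the $V$-completed Dieudonn\'e ring
(so $FV=VF=p$) that is finitely generated over the noetherian subring $W[[V]]$.
If $N$ is one, then $N/VN$ and $N[V]$ are finitely generated $W$-modules killed by $p$.
Put
\[
  \chi_V(N)=\length_W(N/VN)-\length_W(N[V]).
\]
By the snake lemma, $\chi_V$ is additive in exact sequences of $W[V]$-linear maps.

\begin{proposition} \label{p:structure}
Let $N$ be a Cartier module.
Then $N[1/p]$ is an $F$-isocrystal with slopes in $[0,1)$, and for all large $n$,
\[
  \chi_V(N)=\chi_V(N[p^n])+\theta(N[1/p]).
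\]
\end{proposition}

\begin{proof}
Since $N$ is noetherian, $N[p^n]=N[p^\infty]$ for large $n$.
So we may assume that $p$, and hence $V$, is injective on $N$.
Additivity gives $\chi_V(N/pN)=0$.
On finitely generated $k[[V]]$-modules, $\chi_V$ is the rank.
Thus $N/pN$ has finite length, and $N$ is finite free over $W$ by completeness.
The length of $N/VN$ is then the sum of the slopes of $V=pF^{-1}$.
These slopes are at most $1$,
and they are positive because $V$ is topologically nilpotent.
\end{proof}

Let $\Art$ be the category of local Artinian $k$-algebras with residue field $k$,
and let $R_m=k[t]/(t^m)$.
Let $\Phi$ be a functor from $\Art$ to abelian groups of $p$-power exponent with $\Phi(k)=0$.
The substitutions $t\mapsto at$ (for $a\in k$) and $t\mapsto t^p$
define operators $[a]$ and $V$ on $\Phi(R_m)$.
For a prime $\ell\ne p$, the operator
$e_\ell=\ell^{-1}\sum_{\zeta^\ell=1}[\zeta]$ is an idempotent. Put
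\[
  M(\Phi)=\varprojlim_m\bigcap_{\ell\ne p}\Ker\bigl(e_\ell\mid\Phi(R_m)\bigr).
\]
For a smooth formal group, $\ell e_\ell=V_\ell F_\ell$ in Cartier's notation,
so this is the usual module of $p$-typical curves.
In every case below, $M(\Phi)$ is a $W$-module
on which $\sum_ip^i[a_i]\in W$ acts by that same formula,
the sum being finite at each level $m$.
Hence natural transformations between such functors induce $W[V]$-linear maps.

Let $Y$ be a proper $k$-scheme and $G$ a smooth group scheme of finite type over $Y$.
For $R\in\Art$, let $\widehat G(R)$ be the sheaf on $Y$ given by the kernel of
$G(\Order_Y\otimes R)\to G(\Order_Y)$.
It is a successive extension of copies of $\Lie G$,
so its Zariski and \'etale cohomology agree.
Let $\cM(G)$ be the sheaf of $p$-typical curves in $\widehat G$.
By Cartier theory \cite{Zin84},
it is a sheaf of modules over the completed Dieudonn\'e ring of $k$,
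the operator $V$ is injective on it, and
\[
  \cM(G)=\varprojlim_r\cM(G)/V^r,\qquad \cM(G)/V=\Lie G.
\]
For $p^{r-1}<m\le p^r$, the quotient $\cM(G)/V^r$
is the common kernel of the $e_\ell$ on $\widehat G(R_m)$.
For example, $\cM(\Gm)=W\Order_Y$.

We apply these constructions termwise to a bounded complex $G$ of such group schemes.
Reduction from $Y_R$ to $Y$ is split,
so the Artin--Mazur functor of $G$ can be written as
\[
  \Phi^i(Y,G)(R):=\Ker\bigl(H^i(Y_R,G)\to H^i(Y,G)\bigr)=H^i(Y,\widehat G(R)).
\]

\begin{proposition} \label{p:cartier} \mbox{}
\begin{enumerate}
\item The group $M^i(Y,G):=H^i(Y,\cM(G))$ is a Cartier module,
  and it is naturally isomorphic to $M(\Phi^i(Y,G))$.
\item We have $\sum_i(-1)^i\chi_V(M^i(Y,G))=\chi(Y,\Lie G)$.
\item Let $P$ be a group scheme locally of finite type over $k$,
  with formal completion $\widehat P$ at the origin.
  Then $M(\widehat P)$ is a Cartier module and $\chi_V(M(\widehat P))=\dim P$.
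\end{enumerate}
\end{proposition}

\begin{proof}
On the $j$-th graded piece of $\widehat G(R_m)$ for the $t$-adic filtration,
$[\zeta]$ acts by $\zeta^j$.
So $e_\ell=0$ for $\ell\ge m$,
and $\cM(G)/V^r$ is the image of the projector $\prod_\ell(1-e_\ell)$.
Taking this image commutes with cohomology.
The $W$-modules $H^i(Y,\cM(G)/V^r)$ have finite length
and therefore satisfy the Mittag-Leffler condition. This gives
\[
  M^i(Y,G)=\varprojlim_rH^i(Y,\cM(G)/V^r)=M(\Phi^i(Y,G)).
\]
Write $M^i=M^i(Y,G)$.
The kernel of the projection of $M^i$ to the $r$-th term is $V^rM^i$.
Hence $M^i$ is $V$-adically separated and complete.
The exact sequences
\[
  0\to M^i/VM^i\to H^i(Y,\Lie G)\to M^{i+1}[V]\to0
\]
now show that $M^i$ is finitely generated over $W[[V]]$, and they also give (2).

For (3), a $k[[t]]$-point of $P$ factors through the smooth subgroup $P_\red$.
So $M(\widehat P)=M(\widehat{P_\red})$, and (2) applies with $Y=\Spec k$.
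\end{proof}


\section{Selmer group schemes}

We keep $k$ algebraically closed, and write $M^i=M^i(X,\cA)$.
In this section we will read off $\mu_{A/K}$ from $M^1$.

Fix $n\ge1$ and a closed point $x\in X$.
Choose a positive multiple $D$ of $x$ so large that
\begin{equation} \label{e:D}
  H^0(X,(\Lie\cA)(-D))=0
  \quad\text{and}\quad
  \cA(X)[p^n]\to\cA(D)\text{ is injective}.
\end{equation}
This is possible since $A(K)[p^n]$ is finite.
Let $j\colon\cG\to\cA$ be the dilatation of $\cA$ along the zero section over $D$
(\cite[Section 3.2]{BLR90}, \cite{MRR20}).
The group scheme $\cG$ is smooth, separated and of finite type over $X$.
The map $j$ is an isomorphism away from $x$,
the fiber $\cG_x$ is a vector group, and $\Lie\cG=(\Lie\cA)(-D)$.
For flat $X$-schemes $Y$, we have $\cG(Y)=\Ker(\cA(Y)\to\cA(Y\times_XD))$.

Consider the distinguished triangle
\begin{equation} \label{e:triangle}
  \cC'=[\cG\xrightarrow{j}\cA]\longrightarrow
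  \cC=[\cG\xrightarrow{p^nj}\cA]\longrightarrow
  \cC''=[\cA\xrightarrow{p^n}\cA].
\end{equation}
For a $k$-scheme $T$, the complex $\cC'$ on the small \'etale site of $X_T$
is quasi-isomorphic to the pushforward of $\cA|_{D_T}$, because $\cA$ is smooth.
In particular $H^0(X_T,\cC')=Q(T)$,
where $Q$ is the Weil restriction of $\cA|_D$ to $k$, a smooth algebraic group.

\begin{proposition} \label{p:rep}
The functor $T\mapsto H^0(X_T,\cC)$ is represented by
a group scheme $P$ locally of finite type over $k$.
\end{proposition}

\begin{proof}
Let $\mathcal{Y}=[\cA/\cG]$ be the quotient stack for the translation action through $p^nj$.
It is algebraic, quasi-separated and of finite type over $X$.
Its stabilizers over $x$ are closed subgroups of $\cG_x$, hence affine.
Its stabilizers over a point $y\ne x$ are base changes of $\cA_y[p^n]$.
These are affine by Chevalley's theorem, being algebraic groups killed by $p^n$.

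Hall--Rydh \cite[Theorems 1.2 and 1.3]{HR19} prove that
the Weil restriction, along a proper flat morphism of finite presentation,
of a quasi-separated algebraic stack locally of finite presentation with affine stabilizers
is again such a stack.
So the stack $\mathcal{S}\colon T\mapsto\Hom_X(X_T,\mathcal{Y})$
is algebraic, quasi-separated and locally of finite type over $k$.

The isomorphism classes in $\mathcal{S}(T)$ form the group $H^0(X_T,\cC)$,
and every object has automorphism group $I(T)=\Ker(p^nj\mid\cG(X_T))$.
The functor $I$ is a group algebraic space locally of finite type over $k$.
By \eqref{e:D}, it has zero tangent space and $I(k)=0$. Thus $I=0$.
It follows that $\mathcal{S}$ is a quasi-separated group algebraic space
locally of finite type over a field.
Such a space is a scheme (\cite[Lemma 4.2]{Art69}).
\end{proof}

\begin{theorem} \label{t:torsion}
For every $n\ge1$, we have
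\[
  \dim\bigl(\bH^1(X,\cA)[p^n]\bigr)=\chi_V(M^1[p^n]).
\]
\end{theorem}

\begin{proof}
We show that both sides are equal to $\dim P-\dim Q$.

For an algebraically closed field $k'\supset k$, we have $H^1(D_{k'},\cA)=0$.
Thus \eqref{e:triangle} gives exact sequences
\begin{gather*}
  \cA(X_{k'})[p^n]\to Q(k')\to P(k')\to H^0(X_{k'},\cC'')\to0,\\
  0\to\cA(X_{k'})/p^n\to H^0(X_{k'},\cC'')\to H^1(X_{k'},\cA)[p^n]\to0.
\end{gather*}
The maps $Q(T)\to P(T)\to H^1(X_T,\cA)[p^n]$ are defined for all $T$.
The first is therefore a homomorphism of group schemes.
By the full faithfulness recalled in Section \ref{s:notation},
the second defines a homomorphism $\rho$
from the perfection of $P$ to $\bH^1(X,\cA)[p^n]$.
It is surjective on $k'$-points for every $k'$ as above.
In particular its image contains the generic points,
so the target has dimension $\dim P-\dim\Ker\rho$.
The groups $A(K)[p^n]$ and $A(K)/p^n$ are finite, the second by the Lang--N\'eron theorem.
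Taking $k'=k$, we see that $Q(k)\to(\Ker\rho)(k)$ has finite kernel and cokernel.
Hence $\dim\Ker\rho=\dim Q$, which deals with the left-hand side.

Next, $\widehat P=\Phi^0(X,\cC)$ by Proposition \ref{p:rep}.
So $\dim P=\chi_V(M^0(X,\cC))$ by Proposition \ref{p:cartier}.
Likewise $M^0(X,\cC')=M(\widehat Q)$ has $\chi_V=\dim Q$,
while $M^1(X,\cC')=0$ as $D$ has dimension zero.
By \eqref{e:D} we have $M^0(X,\cG)=0$, whence $M^{-1}(X,\cC)=0$.
Thus \eqref{e:triangle} gives exact sequences of Cartier modules
\begin{gather*}
  0\to M^0[p^n]\to M(\widehat Q)\to M^0(X,\cC)\to M^0(X,\cC'')\to0,\\
  0\to M^0/p^n\to M^0(X,\cC'')\to M^1[p^n]\to0.
\end{gather*}
Since $\chi_V(M^0[p^n])=\chi_V(M^0/p^n)$ by additivity,
we obtain $\dim P=\dim Q+\chi_V(M^1[p^n])$.
\end{proof}

\begin{corollary} \label{c:integral}
We have $\mu_{A/K}=\tau(A)-\chi(X,\Lie\cA)-\theta(M^1[1/p])$.
\end{corollary}

\begin{proof}
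The identity component of $\bH^1(X,\cA)$ is unipotent, so it is killed by a power of $p$.
Theorem \ref{t:torsion} for large $n$ and Proposition \ref{p:structure} give
\[
  \chi_V(M^1)=\mu_{A/K}+\theta(M^1[1/p]).
\]
The functor $T\mapsto\cA(X_T)$ is a group scheme locally of finite type,
by the argument of Proposition \ref{p:rep} applied to $\cA$ itself.
Its perfection is $\bH^0(X,\cA)$ and its formal completion is $\Phi^0(X,\cA)$.
Hence $\chi_V(M^0)=\tau(A)$.
We conclude by Proposition \ref{p:cartier} (2),
which says that $\chi_V(M^0)-\chi_V(M^1)=\chi(X,\Lie\cA)$.
\end{proof}


\section{The \texorpdfstring{$F$}{F}-isocrystal of an abelian variety}

Now let $k$ be any perfect field.
For a $k$-variety $Y$, we write $H^i(Y)$ and $H^i_c(Y)$ for rigid cohomology over $W_\Q$.
We use its standard properties \cite{Ber97, Pet03}:
base change, comparison with crystalline cohomology, excision, Poincar\'e duality and Chern classes.
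Two statements will be needed explicitly.

\begin{itemize}
\item[(R1)]
Suppose $k=\kbar$.
Let $S$ be a smooth projective surface and $Y\subset S$ a dense open subset.
Let $\cT\subset H^2(S)$ be spanned by the classes of the curves in $S\setminus Y$.
Then $\cT$ is the kernel of $H^2(S)\to H^2(Y)$,
and $\cT^\perp$ is the image of $H^2_c(Y)\to H^2(S)$.
This follows from excision and duality.
\item[(R2)]
Let $U$ be a smooth curve and $\pi\colon Y\to U$ smooth and projective.
There are overconvergent $F$-isocrystals $R^b\pi_*$ on $U$,
whose fibers are the cohomology groups of the fibers of $\pi$,
and Leray spectral sequences
\[
  H^a_?(U,R^b\pi_*)\Rightarrow H^{a+b}_?(Y)\qquad(?=\emptyset,c).
\]
They are functorial in $Y/U$ and compatible with forgetting supports.
See \cite{Car15} and the six functor formalism in \cite[Section 1]{Abe18},
together with the comparison in \cite{AL22};
see also \cite[Appendix B]{LQ24}.
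\end{itemize}

Let $U\subset X$ be a dense affine open subset over which $A$ has good reduction.
Let $\pi\colon\cB\to U$ be the dual abelian scheme of $\cA|_U$, and put $E_A=R^1\pi_*$.

\begin{definition} \label{d:H}
We set
\[
  \cH(A)=\Image\bigl(H^1_c(U,E_A)\to H^1(U,E_A)\bigr),\qquad\theta_A=\theta(\cH(A)).
\]
\end{definition}

Compare \cite[Appendix]{LLSTT21}.
Shrinking $U$ does not change $\cH(A)$,
since it induces a surjection on $H^1_c$ and an injection on $H^1$.
The functor $A\mapsto\cH(A)$ is covariant and additive,
a homomorphism $u$ acting through pullback by its dual $u^t$.
For finite $k$, Proposition \ref{p:L} will show that $\theta_A$ is the number in the introduction.

Pullback by multiplication by $2$ acts on $R^b\pi_*$ as $2^b$, as one sees on fibers.
By (R2), we may therefore identify $H^1_?(U,E_A)$
with the eigenspace of $[2]^*$ in $H^2_?(\cB)$ for the eigenvalue $2$.

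\begin{proposition} \label{p:additive}
Let $\xi\in H^1(U,E_A)\subset H^2(\cB)$, and let $Y$ be a variety over $U$.
Then the map $\cB(Y)\to H^2(Y)$, $c\mapsto c^*\xi$, is additive.
\end{proposition}

\begin{proof}
Let $s,p_1,p_2\colon\cB\times_U\cB\to\cB$ be the sum and the projections.
They commute with $[2]$, and $s^*=p_1^*+p_2^*$ on $R^1\pi_*$.
Applying the above identification to both abelian schemes gives $s^*\xi=p_1^*\xi+p_2^*\xi$.
Pull this back along a pair $(c,c')$.
\end{proof}


\section{Comparison of slopes} \label{s:slopes}

Assume that $k$ is algebraically closed. The aim of this section is the following:

\begin{theorem} \label{t:slopes} \mbox{}
\begin{enumerate}
\item There is an isomorphism of $F$-isocrystals $M^1(X,\cA)[1/p]\cong\cH(A)^{<1}$.
\item There is an exact sequence
\[
  0\to\MW(A)\otimes\Q_p\to\cH(A)^{F=p}\to V_pH^1(X,\cA)\to0.
\]
If $X$ and $A$ come from a perfect subfield $k_0$ with algebraic closure $k$,
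it can be chosen $\Gal(k/k_0)$-equivariant.
\end{enumerate}
\end{theorem}

We may assume that $A\ne0$.
Since $K$ is infinite, there is a smooth, projective, geometrically connected curve $C/K$
with a rational point $o$ whose Jacobian $J$ surjects onto $A$.
Indeed, take general hypersurface sections of $A$ through the origin
(\cite[Theorem 10.1]{Mil86}, \cite{KA79}).
Then $A$ is isogenous to the image of an idempotent $e\in\End(J)\otimes\Q$.

Let $\varphi\colon S\to X$ be a smooth projective surface over $k$ with generic fiber $C$.
The point $o$ extends to a section.
We take $U$ so small that $S_U\to U$ is smooth.
Let $\cJ$ be the N\'eron model of $J$.
Because of the section, $\Pic^0_{S/X}=\cJ^0$ (\cite[Section 9.5, Theorem 4 (b)]{BLR90}).
Let $\cP$ be the universal line bundle on $S\times_X\cJ^0$, rigidified along $o$.
It is trivial on $S\times0$.
Over $U$, it defines the Albanese map $\iota\colon S_U\to\cB$
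to the dual abelian scheme $\cB$ of $\cJ|_U$.

For a smooth projective surface $Y$, let $H^2_\tr(Y)$
be the quotient of $H^2(Y)$ by the span of the divisor classes, and put $\Br(Y)=H^2(Y,\Gm)$.
By \cite[Chapter II, Corollaire 3.5, Th\'eor\`eme 5.5 and (5.8.5)]{Ill79},
there are isomorphisms, functorial in $Y$,
\begin{equation} \label{e:illusie}
  H^2_\tr(Y)^{<1}\cong H^2(Y,W\Order_Y)[1/p],\qquad
  H^2_\tr(Y)^{F=p}\cong V_p\Br(Y).
\end{equation}
These will give the theorem for $J$.
To apply $e$, we have to compare two actions of $\End(J)$.
We do so by expressing an endomorphism through pullbacks alone.

\begin{proposition} \label{p:corr}
Let $u\in\End(J)$.
There are a connected smooth projective surface $S'$ over $X$,
integers $n_1,\dots,n_r$ and $X$-morphisms $b,b_1,\dots,b_r\colon S'\to S$,
with $b$ surjective, such that
\begin{equation} \label{e:corr}
  u^t\circ\iota\circ b=\sum_in_i\,(\iota\circ b_i)\quad\text{in }\cB(S'_U).
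\end{equation}
The map $b^*\colon H^2_\tr(S)\to H^2_\tr(S')$ is injective.
\end{proposition}

\begin{proof}
Let $L=k(S)$, and let $\eta\in C(L)$ be the generic point.
The group $J^t(\overline L)$ is generated by $\iota(C(\overline L))$.
So $u^t\iota(\eta)=\sum n_i\iota(y_i)$
with $y_i\in C(L')$ for some finite extension $L'/L$, possibly inseparable.
By resolution of singularities and of indeterminacy for surfaces,
$L'$ has a smooth projective model $S'$
on which $\eta$ and the $y_i$ extend to morphisms $b$ and $b_i$.
The relation holds generically, hence on $S'_U$.
The last claim holds because $b_*b^*=\deg b$ and $b_*$ preserves divisor classes.
\end{proof}

We fix $u$ and these data for the next two propositions.

\begin{proposition} \label{p:brauer}
There are homomorphisms $\beta_R\colon H^1(X_R,\cJ^0)\to H^2(S_R,\Gm)$,
natural in $R\in\Art$ and independent of $u$, with the following properties.
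\begin{enumerate}
\item They induce isomorphisms $\Phi^1(X,\cJ)\cong\Phi^2(S,\Gm)$
  and $V_pH^1(X,\cJ)\cong V_p\Br(S)$.
\item We have $b^*\circ\beta_R\circ u=\sum_in_i\,b_i^*\circ\beta_R$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\psi\colon Y\to X$ be either $S\to X$ or $S'\to X$, with Stein factorization $X'$.
Consider the \'etale Leray spectral sequence for $\Gm$ along $\psi\colon Y_R\to X_R$.
We have $H^2(X_R,\psi_*\Gm)=H^2(X'_R,\Gm)=0$,
by Tsen's theorem and the vanishing of $H^2(X',\Order_{X'})$.
Hence there is a functorial injection
\begin{equation} \label{e:leray}
  \Ker\bigl(H^2(Y_R,\Gm)\to H^0(X_R,R^2\psi_*\Gm)\bigr)
  \hookrightarrow H^1(X_R,R^1\psi_*\Gm).
\end{equation}
For $Y=S$, the sheaf $R^2\varphi_*\Gm$ vanishes.
This is Artin's theorem \cite[Corollaire 3.2]{Gro68} when $R=k$,
and the general case follows since $R^2\varphi_*\Order_S=0$.
The section of $\varphi$ makes \eqref{e:leray} surjective.
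So $H^2(S_R,\Gm)=H^1(X_R,R^1\varphi_*\Gm)$,
and we let $\beta_R$ be induced by the inclusion $\cJ^0\subset R^1\varphi_*\Gm$.

(1) A line bundle that is trivial modulo the maximal ideal of $R$ lies in $\Pic^0$.
Thus the kernels of reduction on $\cJ^0$ and on $R^1\varphi_*\Gm$ coincide,
which gives the first isomorphism.
For $R=k$, the quotient $R^1\varphi_*\Gm/\cJ^0$ is an extension of $\Z$
by a skyscraper sheaf with finitely generated stalks.
Its $H^0$ is finitely generated and its $H^1$ vanishes.
So $\beta_k$ is surjective with finitely generated kernel.
Also $H^1(X,\cJ^0)\to H^1(X,\cJ)$ is surjective with finite kernel,
and its target is a subgroup of the torsion group $H^1(K,J)$.
Therefore $\Ker\beta_k$ is finite, and the second isomorphism follows.

(2) On the regular scheme $S'\times_X\cJ^0$, consider the line bundle
\[
  \mathcal{L}=(b\times u)^*\cP\otimes\bigotimes_i(b_i\times1)^*\cP^{\otimes-n_i}.
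\]
By \eqref{e:corr}, it is trivial over the generic point of $S'$.
The projection to $S'$ is smooth with geometrically connected fibers,
so every divisor not meeting the generic fiber is a pullback from $S'$.
Hence $\mathcal{L}$ comes from $S'$.
Restricting to the zero section shows that $\mathcal{L}$ is trivial.
Consequently $b^*\circ u=\sum n_ib_i^*$ as maps from $\cJ^0$
to the sheaf $R^1\psi_*\Gm$ of $S'_R/X_R$.
Classes pulled back from $H^2(S_R,\Gm)$ lie in the source of \eqref{e:leray} for $S'$.
The injectivity of that map gives the claim.
\end{proof}

\begin{proposition} \label{p:rigid}
There is an exact sequence of $F$-isocrystals, independent of $u$,
\[
  0\to\MW(J)\otimes W_\Q(-1)\to\cH(J)\to H^2_\tr(S)\to0,
\]
whose first map commutes with $\End(J)$.
The induced action of $u$ on $H^2_\tr(S)$ satisfies $b^*\circ u=\sum_in_i\,b_i^*$.
\end{proposition}

\begin{proof}
Pullback by $\iota$ identifies $E_J$ with $R^1\varphi_*$ on $U$.
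Since $U$ is an affine curve, $H^2(U,\cdot)$ and $H^0_c(U,\cdot)$ vanish.
So (R2) shows that $\iota^*\colon H^1(U,E_J)\to H^2(S_U)$ is injective and that
\begin{equation} \label{e:compact}
  H^2_c(S_U)=\varphi^*H^2_c(U)\oplus\iota^*H^1_c(U,E_J).
\end{equation}
The first summand maps to zero in $H^2(S_U)$.
Hence $\iota^*$ identifies $\cH(J)$ with the image of $H^2_c(S_U)\to H^2(S_U)$.
By (R1) for $Y=S_U$, this is the image of $\cT^\perp$ in $H^2(S)/\cT$.

The intersection form is nondegenerate on $\NS:=\NS(S)\otimes W_\Q\subset H^2(S)$. Thus
\[
  \cT^\perp=(\cT^\perp\cap\NS)\oplus\NS^\perp,\qquad\NS^\perp\cong H^2_\tr(S).
\]
By the Shioda--Tate theorem \cite{Shi99}, the image of $\cT^\perp\cap\NS$ in $\NS/\cT$
is $\MW(J)\otimes W_\Q$.
Here $a\in J(K)$ corresponds to the first Chern class
of the line bundle of degree zero on $S_U/U$ that it defines.
This gives the exact sequence.

The point $a$ also defines a rigidified line bundle $\cP_a$ on $\cB$,
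whose pullback by $\iota$ is the line bundle just mentioned.
We have $[2]^*\cP_a\cong\cP_a^{\otimes2}$, so $c_1(\cP_a)\in H^1(U,E_J)$.
The first map of the sequence is therefore $a\mapsto c_1(\cP_a)$.
It commutes with $u$ because $\cP_{ua}\cong(u^t)^*\cP_a$.

Finally, let $\xi\in\cH(J)$.
Proposition \ref{p:additive} and \eqref{e:corr} give
\[
  b^*\iota^*(u^t)^*\xi=\sum_in_i\,b_i^*\iota^*\xi\quad\text{in }H^2(S'_U).
\]
By (R1), the kernel of $H^2(S')\to H^2(S'_U)$ is spanned by divisor classes.
So the required relation holds in $H^2_\tr(S')$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:slopes}]
Propositions \ref{p:brauer} (1) and \ref{p:cartier} (1) give a $W[V]$-linear isomorphism
$M^1(X,\cJ)\cong H^2(S,W\Order_S)$.
After inverting $p$, it commutes with $F=pV^{-1}$.
With \eqref{e:illusie}, we get
\begin{equation} \label{e:two}
  M^1(X,\cJ)[1/p]\cong H^2_\tr(S)^{<1},\qquad
  V_pH^1(X,\cJ)\cong H^2_\tr(S)^{F=p}.
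\end{equation}
The functors $H\mapsto H^{<1}$ and $H\mapsto H^{F=p}$ are exact on $F$-isocrystals over $k$.
So Proposition \ref{p:rigid} yields both statements for $J$.

An element $u\in\End(J)$ acts on each right-hand side of \eqref{e:two} in two ways:
through the left-hand side, and through $\cH(J)$.
By Propositions \ref{p:brauer} (2) and \ref{p:rigid},
both actions become $\sum n_ib_i^*$ after composition with $b^*$.
Since $b^*$ is injective, they coincide.
The isomorphism and the exact sequence for $J$ are thus $\End(J)$-equivariant.
All their terms are additive functors of the abelian variety with values in $\Q$-vector spaces.
Taking the images of $e$ proves the theorem for $A$.

In the presence of $k_0$, choose $C,o,e,S,U$ over $k_0$.
The maps above are canonical in these data, so they commute with $\Gal(k/k_0)$.
The surface $S'$ played no role in their definition.
\end{proof}


\section{The \texorpdfstring{$\mu$}{mu}-invariant formula: general base field case}

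Let $k$ be any perfect field of characteristic $p>0$.

\begin{theorem} \label{t:general}
For every abelian variety $A/K$, we have
\[
  \mu_{A/K}=\tau(A)-\chi(X,\Lie\cA)-\theta_A=h(A)+(g-1)\dim A+\tau(A)-\theta_A.
\]
\end{theorem}

\begin{proof}
The N\'eron model, the trace, $\bH^1(X,\cA)$ and $\cH(A)$
commute with base change to $\kbar$, so we may assume $k=\kbar$.
Then $\theta(M^1(X,\cA)[1/p])=\theta_A$ by Theorem \ref{t:slopes} (1).
The first equality is now Corollary \ref{c:integral},
and the second is the Riemann--Roch theorem.
\end{proof}

In the notation of \cite{GRS26},
the theorem reads $\theta_A=\chi^0(X,\cA)-\chi(X,\Lie\cA)$.

Let $f\colon A_1\to A_2$ be an isogeny.
As in \cite{GRS26}, let $\cN_f$ be the closure of its kernel in $\cA_1$,
put $\cA_2'=\cA_1/\cN_f$, and let $c(f)=\deg\Lie\cA_2-\deg\Lie\cA_2'$ be its conductor.

\begin{corollary} \label{c:isogeny}
We have $\mu_{A_2/K}-\mu_{A_1/K}=h(A_2)-h(A_1)=\deg(R\Lie\cN_f)-c(f)$.
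\end{corollary}

\begin{proof}
The other terms in Theorem \ref{t:general} are isogeny invariants.
The second equality comes from the distinguished triangle
$R\Lie\cN_f\to\Lie\cA_1\to\Lie\cA_2'$.
\end{proof}


\section{The main conjecture: finite base field case}

In this section $k$ is finite with $q=p^a$ elements.
Write $F_q=F^a$, which acts linearly on $F$-isocrystals over $k$.
The following proposition completes the proof of Theorem \ref{t:A}.

\begin{proposition} \label{p:L}
We have $\det(1-tF_q\mid\cH(A))=P_1(t)$.
In particular, the two definitions of $\theta_A$ agree.
\end{proposition}

\begin{proof}
By the trace formula \cite{ELS93},
the product of the Euler factors of $A$ over $U$ is
\[
  \det(1-tF_q\mid H^1_c(U,E_A))\big/\det(1-tF_q\mid H^2_c(U,E_A)).
\]
The finitely many other Euler factors involve only weights $0$ and $1$.
The space $H^2_c(U,E_A)$ is pure of weight $3$,
since its dual embeds into a fiber of $E_A^\vee(1)$.
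So $P_1$ is the factor of weight $2$ of the numerator above.
It remains to see that $\cH(A)$ is pure of weight $2$
and that the kernel of $H^1_c(U,E_A)\to\cH(A)$ has weights $\le1$.

Both properties pass to direct summands,
so we may take $A=J$ as in Section \ref{s:slopes}.
We check them after base change to $\kbar$, keeping track of $F_q$.
Then $\cH(J)$ is a subquotient of $H^2(S)$, which is pure of weight $2$.
An element of the kernel of $H^2_c(S_U)\to H^2(S_U)$ maps into $\cT\cap\cT^\perp$.
By Zariski's lemma this is the line spanned by the class of a fiber,
that is, the image of $\varphi^*H^2_c(U)$.
By \eqref{e:compact} and excision,
the kernel of $H^1_c(U,E_J)\to\cH(J)$ is therefore a quotient of $H^1(S\setminus S_U)$.
This is the $H^1$ of a projective curve, so it has weights $\le1$ (\cite{Ked06}).
\end{proof}

\begin{theorem} \label{t:IMC}
The characteristic ideal of $\mathfrak{X}_A$ is generated by
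\[
  q^{\,h(A)+(g-1)\dim A+\tau(A)}\,P_1(q^{-1}\gamma^{-1}).
\]
\end{theorem}

\begin{proof}
Let $k_\infty$ be the constant field of $K_\infty$ and $\Delta=\Gal(\kbar/k_\infty)$.
This profinite group has order prime to $p$.
Put $\Sigma=\Sel(A/K_\infty)[p^\infty]$.
The Kummer sequence, whose first term is divisible, gives an exact sequence
\[
  0\to A(K_\infty)\otimes\Q_p\to V_p\Sigma\to V_p\Sha(A/K_\infty)\to0.
\]
The first term is $(\MW(A_{K\kbar})\otimes\Q_p)^\Delta$,
because the $\kbar$-points of the trace are torsion.

For a finite extension $k'/k$, the group $H^1(X_{k'},\cA)$ consists of the classes in $H^1(Kk',A)$
that split over an unramified extension at every place.
By \cite[Chapter I, Proposition 3.8]{Mil06},
$\Sha(A/Kk')$ is then the kernel of its map to $\bigoplus_wH^1(k(w),\pi_0(\cA_w))$.
The $p$-part of this sum vanishes in the limit over $k'\subset k_\infty$.
With the Hochschild--Serre spectral sequence, we get
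\[
  \Sha(A/K_\infty)[p^\infty]=H^1(X_{k_\infty},\cA)[p^\infty]
  =H^1(X_{\kbar},\cA)[p^\infty]^\Delta.
\]
Theorem \ref{t:slopes} (2) now shows that $\gamma$ has the same characteristic polynomial
on $V_p\Sigma$ as on the $\Delta$-invariants of
$H:=(\cH(A)\otimes_WW(\kbar))^{F=p}$.

On $H$, the operator $F^a$ equals $q$.
It is also the product of $F_q\otimes1$ and the arithmetic Frobenius.
Moreover, $H$ is a $\Q_p$-structure on the slope $1$ part of $\cH(A)\otimes_WW(\kbar)$.
By Proposition \ref{p:L}, the eigenvalues of the arithmetic Frobenius on $H$ are thus
the $q/\alpha$, where $\alpha$ runs through the reciprocal roots of $P_1$ with $v_q(\alpha)=1$.
Taking $\Delta$-invariants keeps those with $v_q(\alpha/q-1)>0$.
Since $\mathfrak{X}_A\otimes\Q_p$ is the dual of $V_p\Sigma$,
the structure theorem for $\Lambda$-modules shows that the characteristic ideal is generated by
\begin{equation} \label{e:char}
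  q^{\mu_{A/K}}\prod_{v_q(\alpha/q-1)>0}(\gamma-\alpha/q).
\end{equation}

Now extend the coefficients of $\Lambda$ so that they contain all $\alpha$,
and consider a factor $1-\alpha q^{-1}\gamma^{-1}$ of $P_1(q^{-1}\gamma^{-1})$.
If $v_q(\alpha)<1$, it is $\alpha/q$ times a unit.
If $v_q(\alpha/q-1)>0$, it is $\gamma-\alpha/q$ times a unit.
In all other cases it is a unit.
Hence \eqref{e:char} equals $q^{\mu_{A/K}+\theta_A}P_1(q^{-1}\gamma^{-1})$ up to a unit.
Theorem \ref{t:general} gives the exponent.
\end{proof}


\section{Flat Euler characteristics in higher dimension}

Let $k$ be perfect, $\pi\colon Y\to\Spec k$ a projective scheme
and $\cN$ a finite flat group scheme over $Y$.
Bragg--Olsson \cite{BO21} prove that each fppf sheaf $B^i=R^i\pi_*\cN$
is represented by a group scheme of finite type over $k$.

\begin{theorem} \label{t:euler}
We have $B^i=0$ for large $i$, and
\[
  \sum_i(-1)^i\dim B^i=\chi(Y,R\Lie\cN).
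\]
If $k=\F_q$, then the groups $H^i(Y,\cN)$ are finite, almost all of them vanish, and
$\prod_i(\#H^i(Y,\cN))^{(-1)^i}=q^{\chi(Y,R\Lie\cN)}$.
\end{theorem}

\begin{proof}
For the first sentence we may assume $k=\kbar$.
A finite flat group scheme is quasi-isomorphic to a complex of smooth affine group schemes
in degrees $0$ and $1$ (\cite[Chapter III, Theorem A.5]{Mil06}),
whose complex of Lie algebras is its Lie complex.
So Proposition \ref{p:cartier} applies to $\cN$.
It also applies to the infinitesimal groups $I^i=B^i/B^i_\red$ over $\Spec k$.

For $R\in\Art$ and $s\ge1$, we have $H^s(R,B^i)=H^s(R,I^i)$, and this vanishes for $s\ge2$.
The Leray spectral sequence therefore gives exact sequences of functors
\[
  0\to\Phi^1(\Spec k,I^{i-1})\to\Phi^i(Y,\cN)\to\widehat{B^i}\to0.
\]
For large $i$, both $\Phi^i(Y,\cN)$ and $B^i(k)=H^i(Y,\cN)$ vanish
for reasons of cohomological dimension, so $B^i=0$.
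The sequences stay exact after applying $M$,
by the projector and Mittag-Leffler arguments in the proof of Proposition \ref{p:cartier}.
We have $M^0(\Spec k,I^i)=0$ and $\chi(\Spec k,R\Lie I^i)=0$.
Hence $\chi_V(M^1(\Spec k,I^i))=0$ by Proposition \ref{p:cartier} (2).
It follows that $\chi_V(M^i(Y,\cN))=\dim B^i$,
and another application of Proposition \ref{p:cartier} (2) gives the formula.

Now let $k=\F_q$.
Infinitesimal groups have no cohomology over $k$, so $H^s(k,B^i)=H^s(k,B^i_\red)$.
The group $B^i$ is killed by a positive integer,
so the identity component of $B^i_\red$ is unipotent.
By Lang's theorem, $H^s(k,B^i)$ is finite, vanishes for $s\ge2$, and satisfies
$\#H^0(k,B^i)/\#H^1(k,B^i)=q^{\dim B^i}$
(see \cite[Proposition 3.1]{GRS26}).
The Leray spectral sequence for $\pi$ finishes the proof.
\end{proof}


\begin{thebibliography}{LLSTT21}

\bibitem[Abe18]{Abe18}
T. Abe, \emph{Langlands correspondence for isocrystals and the existence of crystalline companions for curves},
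J. Amer. Math. Soc. 31 (2018).

\bibitem[AL22]{AL22}
T. Abe and C. Lazda, \emph{A comparison between compactly supported rigid and $\mathcal{D}$-module cohomology},
preprint (2022).

\bibitem[Art69]{Art69}
M. Artin, \emph{Algebraization of formal moduli: I}, in Global Analysis, Univ. Tokyo Press, 1969.

\bibitem[AM77]{AM77}
M. Artin and B. Mazur, \emph{Formal groups arising from algebraic varieties},
Ann. Sci. \'Ec. Norm. Sup\'er. 10 (1977).

\bibitem[BBL10]{BBL10}
A. Bandini, F. Bars and I. Longhi, \emph{Aspects of Iwasawa theory over function fields}, arXiv:1005.2289.

\bibitem[Ber97]{Ber97}
P. Berthelot, \emph{Finitude et puret\'e cohomologique en cohomologie rigide}, Invent. Math. 128 (1997);
\emph{Dualit\'e de Poincar\'e et formule de K\"unneth en cohomologie rigide}, C. R. Acad. Sci. Paris 325 (1997).

\bibitem[BLR90]{BLR90}
S. Bosch, W. L\"utkebohmert and M. Raynaud, \emph{N\'eron models}, Springer, 1990.

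\bibitem[BO21]{BO21}
D. Bragg and M. Olsson, \emph{Representability of cohomology of finite flat abelian group schemes},
arXiv:2107.11492.

\bibitem[BO26]{BO26}
D. Bragg and M. Olsson, \emph{The structure of flat cohomology}, arXiv:2612.38038.

\bibitem[Car15]{Car15}
D. Caro, \emph{Sur la pr\'eservation de la surconvergence par l'image directe d'un morphisme propre et lisse},
Ann. Sci. \'Ec. Norm. Sup\'er. 48 (2015).

\bibitem[Con06]{Con06}
B. Conrad, \emph{Chow's $K/k$-image and $K/k$-trace, and the Lang--N\'eron theorem}, Enseign. Math. 52 (2006).

\bibitem[ELS93]{ELS93}
J.-Y. \'Etesse and B. Le Stum, \emph{Fonctions $L$ associ\'ees aux $F$-isocristaux surconvergents I},
Math. Ann. 296 (1993).

\bibitem[GRS26]{GRS26}
S. Ghosh, J. Ray and T. Suzuki, \emph{On $\mu$-invariants and isogenies for abelian varieties over function fields},
arXiv:2407.21431, version of June 25, 2026.

\bibitem[Gro68]{Gro68}
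A. Grothendieck, \emph{Le groupe de Brauer III}, in Dix expos\'es sur la cohomologie des sch\'emas,
North-Holland, 1968.

\bibitem[HR19]{HR19}
J. Hall and D. Rydh, \emph{Coherent Tannaka duality and algebraicity of Hom-stacks},
Algebra Number Theory 13 (2019).

\bibitem[Ill79]{Ill79}
L. Illusie, \emph{Complexe de de Rham--Witt et cohomologie cristalline},
Ann. Sci. \'Ec. Norm. Sup\'er. 12 (1979).

\bibitem[IR83]{IR83}
L. Illusie and M. Raynaud, \emph{Les suites spectrales associ\'ees au complexe de de Rham--Witt},
Publ. Math. IH\'ES 57 (1983).

\bibitem[Kah14]{Kah14}
B. Kahn, \emph{A motivic formula for the $L$-function of an abelian variety over a function field},
arXiv:1401.6847.

\bibitem[KT03]{KT03}
K. Kato and F. Trihan, \emph{On the conjectures of Birch and Swinnerton-Dyer in characteristic $p>0$},
Invent. Math. 153 (2003).

\bibitem[Ked06]{Ked06}
K. Kedlaya, \emph{Fourier transforms and $p$-adic `Weil II'}, Compos. Math. 142 (2006).

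\bibitem[KA79]{KA79}
S. Kleiman and A. Altman, \emph{Bertini theorems for hypersurface sections containing a subscheme},
Comm. Algebra 7 (1979).

\bibitem[LLSTT21]{LLSTT21}
K.-F. Lai, I. Longhi, T. Suzuki, K.-S. Tan and F. Trihan,
\emph{On the $\mu$-invariants of abelian varieties over function fields of positive characteristic},
Algebra Number Theory 15 (2021), 863--907.

\bibitem[LLTT16]{LLTT16}
K.-F. Lai, I. Longhi, K.-S. Tan and F. Trihan,
\emph{The Iwasawa main conjecture for semistable abelian varieties over function fields}, Math. Z. 282 (2016).

\bibitem[LQ24]{LQ24}
Z. Li and Y. Qin, with an appendix by V. Ertl, \emph{On $p$-torsions of geometric Brauer groups},
arXiv:2406.19518.

\bibitem[MRR20]{MRR20}
A. Mayeux, T. Richarz and M. Romagny, \emph{N\'eron blowups and low-degree cohomological applications},
preprint (2020).

\bibitem[Mil75]{Mil75}
J. S. Milne, \emph{On a conjecture of Artin and Tate}, Ann. of Math. 102 (1975).

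\bibitem[Mil86]{Mil86}
J. S. Milne, \emph{Jacobian varieties}, in Arithmetic Geometry, Springer, 1986.

\bibitem[Mil06]{Mil06}
J. S. Milne, \emph{Arithmetic duality theorems}, second edition, BookSurge, 2006.

\bibitem[OT09]{OT09}
T. Ochiai and F. Trihan, \emph{On the Selmer groups of abelian varieties over function fields of characteristic $p>0$},
Math. Proc. Cambridge Philos. Soc. 146 (2009).

\bibitem[Pet03]{Pet03}
D. Petrequin, \emph{Classes de Chern et classes de cycles en cohomologie rigide},
Bull. Soc. Math. France 131 (2003).

\bibitem[Sch87]{Sch87}
P. Schneider, \emph{The $\mu$-invariant of isogenies}, J. Indian Math. Soc. 52 (1987).

\bibitem[Shi99]{Shi99}
T. Shioda, \emph{Mordell--Weil lattices for higher genus fibration over a curve},
in New Trends in Algebraic Geometry, Cambridge Univ. Press, 1999.

\bibitem[Suz20a]{Suz20a}
T. Suzuki, \emph{Duality for cohomology of curves with coefficients in abelian varieties},
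Nagoya Math. J. 240 (2020).

\bibitem[Suz20b]{Suz20b}
T. Suzuki, \emph{Grothendieck's pairing on N\'eron component groups: Galois descent from the semistable case},
Kyoto J. Math. 60 (2020).

\bibitem[TTT26]{TTT26}
K.-S. Tan, F. Trihan and K.-W. Tsoi,
\emph{Iwasawa main conjecture for ordinary semistable elliptic curves over global function fields},
arXiv:2603.11615.

\bibitem[TV17]{TV17}
F. Trihan and D. Vauclair,
\emph{On the non commutative Iwasawa main conjecture for abelian varieties over function fields},
arXiv:1702.04620.

\bibitem[Ulm19]{Ulm19}
D. Ulmer, \emph{On the Brauer--Siegel ratio for abelian varieties over function fields},
Algebra Number Theory 13 (2019).

\bibitem[Zin84]{Zin84}
T. Zink, \emph{Cartiertheorie kommutativer formaler Gruppen}, Teubner, 1984.

\end{thebibliography}

\end{document}
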